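\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\Area}{\operatorname{Area}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Infinite genus with a flat tangent cone]{An embedded minimal surface of infinite genus asymptotic to a triple plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a properly embedded minimal surface in euclidean space which has infinite genus and whose tangent cone at infinity is a plane of multiplicity three. No smaller multiplicity is possible. The height of the surface grows like the cube root of the radius, and its curvature is unbounded.
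\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a properly embedded minimal surface in $\R^3$ with quadratic area growth. As $\lambda\to0$, the surfaces $\lambda M$ subconverge to a cone with multiplicities, called a tangent cone at infinity. The purpose of this paper is to decide whether infinite topology of $M$ can always be detected in this cone.

If $M$ has finite genus, then it has finite total curvature \cite{Co,MR}, and the cone is a multiple plane. The classical examples of infinite genus are the singly periodic Scherk surfaces and the saddle towers of H. Karcher \cite{K}. Their handles line up along the singular line of a cone which is not flat. Recently Y. Bi \cite{Bi} proved a conjecture of W. Meeks (see \cite{MW}): a connected, properly embedded minimal surface with the area growth of two planes is a catenoid or a singly periodic Scherk surface. So a double plane at infinity forces finite topology. We show that a triple plane does not. Points of $\R^3=\C\times\R$ are written $(z,h)$.

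\begin{theorem}\label{th1}
There exists a connected, complete, properly embedded minimal surface $M\subset\R^3$ without boundary such that
\begin{enumerate}
\item $M$ has infinite genus and one end,
\item as $\lambda\to0$, $\lambda M$ converges in the sense of varifolds to the plane $h=0$ with multiplicity three,
\item for some constant $C$ and all large $r$,
$$C^{-1}r^{1/3}\leq\max\{|h|:(z,h)\in M,\ |z|\leq r\}\leq Cr^{1/3},$$
\item the Gauss curvature of $M$ is unbounded.
\end{enumerate}
\end{theorem}

Together with the monotonicity formula and Bi's theorem, this gives

\begin{corollary}
The least multiplicity of a plane which is a tangent cone at infinity of a properly embedded minimal surface of infinite topology in $\R^3$ is three.
\end{corollary}

T. Colding and W. Minicozzi \cite{CM} proved that a proper minimal surface whose height grows sublinearly has quadratic area growth. Theorem \ref{th1} shows that such a surface need not have finite total curvature, even if it is embedded. To our knowledge, no complete embedded example was known whose height is sublinear and more than logarithmic. M. Traizet \cite{T2} constructed an example with unbounded curvature, but it has infinitely many ends, so its area growth is not quadratic.

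There is a parallel local problem. C. De Lellis, J. Hirsch, Z. Lihn and L. Spolaor \cite{DHLS} constructed immersed minimal hypersurfaces of dimension at least three, for a smooth non-euclidean metric, whose topology accumulates at a point with a flat tangent cone. They ask for euclidean and for embedded examples. Our surface is euclidean and embedded, but its topology accumulates at infinity, so it leaves the local question open. Nor do we decide whether a middle end \cite{CKMR}, whose height is at most logarithmic, can have infinite genus.

\medskip

Heuristically, we start from the graph of the three-valued function $\operatorname{Re}z^{1/3}$. Two of its sheets cross over the positive real axis, and two over the negative real axis. We replace each crossing by an infinite row of catenoidal necks, and the branch point by a Costa-Hoffman-Meeks surface.

Infinitely many necks were glued by F. Morabito and M. Traizet \cite{MT}, starting from a balanced, non-degenerate configuration with a bounded number of necks on each sheet. Here each sheet carries infinitely many necks, their sizes tend to zero, and no balanced configuration is given in advance. Instead we maximize a renormalized area over the sizes, the positions and the \emph{number} of the necks, charging a fixed price for each neck. Comparison with simple competitors gives all the estimates, and non-degeneracy of the configuration is never needed.

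Several ingredients come from earlier work. The forces between necks are those of \cite{T1,MT}. A. Chu and D. Stern \cite{CS} obtain minimal doublings from critical points of a Coulomb energy. Maximizing a reduced energy is a standard device for solutions with many peaks, see \cite{LNW}. The averaging in section \ref{s-sep} adapts an argument of E. Lieb for Coulomb gases, see \cite{PS}. L. Hauswirth and F. Pacard \cite{HP} used Costa-Hoffman-Meeks surfaces as building blocks, relying as we do on their nullity \cite{N,Mo}.

\section{Configurations and energy, main result}

Let $\Gamma$ be the group generated by $(z,h)\mapsto(\bar z,h)$ and $(z,h)\mapsto(-\bar z,-h)$. All our surfaces are invariant under $\Gamma$. We write $D(q,r)$ for a disk in $\C$.

\begin{definition}
A configuration of mass $m$ is a measure $\sum_{j=0}^Nc_j\delta_{p_j}$ of total mass $m$, where $p_0=0$, $1\leq p_1<\dots<p_N$, $c_0\geq0$, and $c_j>0$ for $j\geq1$.
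\end{definition}

There will be a Costa-Hoffman-Meeks surface of size $c_0$ at the origin, and necks of size $c_j$ at $\pm p_j$. Let $n(r)=\sum_{p_j\leq r}c_j$ and
$$P(z)=c_0\log|z|+\sum_{j\geq1}c_j\log|1-z/p_j|.$$
The three sheets will be close to the graphs of
$$u_1(z)=-P(z),\qquad u_2(z)=P(z)-P(-z),\qquad u_3(z)=P(-z).$$
We put $w(z)=2P(z)-P(-z)$, so that $u_2-u_1=w(z)$ and $u_3-u_2=w(-z)$.

For $x,y\geq0$ define
$$k(x,y)=2\log|x-y|-\log(x+y)\quad\text{if }x\neq y,$$
together with $k(x,x)=-\log 2x$ for $x>0$, and $k(0,0)=0$. Given $\kappa,\Lambda>0$, the energy of a configuration is
$$\E=\sum_{i,j}c_ic_j\,k(p_i,p_j)-2\kappa\sum_jc_jp_j-\Lambda N.$$
The derivative of the first term with respect to $p_j$ is a multiple of the force on the neck at $p_j$. The second term confines the necks, and will disappear in the limit. The third is the price of the necks.

\begin{definition}
Let $R$ be a large number, $\xi_j=\max(p_j,R)$ and $r_j=\xi_j^{1/4}$. A configuration is $R$-admissible if
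\begin{align}
&p_j\geq\max(R,j^{8/3}),\qquad p_j-p_{j-1}\geq p_j^{1/2}&&(j\geq1),\label{adm1}\\
&\xi_j^{-1/20}\leq c_j\leq1&&(j\geq0).\label{adm2}
\end{align}
\end{definition}

Let $Z=\{0,\pm p_1,\pm p_2,\dots\}$, let $z\in\C$ and $s=R+|z|$. If $q_0$ is a point of $Z$ nearest to $z$, then \eqref{adm1} implies
\begin{equation}\label{far}
\sum_{q\in Z\setminus\{q_0\}}\frac1{|z-q|}\leq Cs^{-1/2}\log s.
\end{equation}
Indeed, the points of modulus comparable to $s$ are at least $s^{1/2}/C$ apart, and the others contribute $O(s^{-5/8})$.

All these notions except $\E$ make sense for infinite sequences. Here is the main result.

\begin{theorem}\label{th2}
There are $\gamma,C>0$ such that the following holds for all small $\varepsilon>0$, with $R=\varepsilon^{-\gamma}$. There is an infinite $R$-admissible sequence $(p_j,c_j)$ with $c_j\to0$ and
\begin{equation}\label{growth}
n(r)\leq r^{1/3},\qquad P(-r)\geq\varepsilon r^{1/3}/C-C\log(2+r)\qquad(r\geq1),
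\end{equation}
and a $\Gamma$-invariant, properly embedded minimal surface $M$ with these properties.
\begin{enumerate}
\item Over the complement of the disks $D(\pm p_j,r_j)$, $M$ consists of three graphs $U_1<U_2<U_3$ with $|U_k-u_k|\leq1$.
\item Over $D(0,r_0)$, a compact surface of genus two joins the three graphs. Over $D(p_j,r_j)$, $j\geq1$, the third graph continues and an annulus joins the first two. After scaling by $1/c_j$, the central part of this annulus is $C^1$-close to the unit catenoid.
\item The area of $M$ over $D(0,r)$ is $3\pi r^2+o(r^2)$.
\end{enumerate}
\end{theorem}

Theorem \ref{th1} follows. Infinitely many annuli join each pair of consecutive sheets, so $M$ has infinite genus and one end. The curvature is unbounded because $c_j\to0$. The first bound in \eqref{growth} gives $P(z)\leq C(1+|z|)^{1/3}$, which bounds $U_3$ from above and $U_1$ from below. With the convex hull property this gives the upper bound on the height. The lower bound comes from the second inequality in \eqref{growth}. Hence every tangent cone at infinity is supported in $h=0$. By the constancy theorem and point (3) of theorem \ref{th2}, it is this plane with multiplicity three.

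\section{Almost maximal configurations}\label{s-conf}

Fix $C_0\geq1$ and let $\Lambda=100C_0$. We call a configuration \emph{almost maximal} if $\E$ cannot be increased by more than $C_0$ by changing the measure at three points or fewer, keeping the same mass. In this section, constants depend only on $C_0$.

\begin{proposition}\label{p-conf}
There are $\gamma,C>0$ with the following property. Let $\varepsilon$ be small, $R=\varepsilon^{-\gamma}$, $m\geq2$ and $\kappa=\varepsilon^3/m^2$. Then every almost maximal configuration of mass $m$ satisfies \eqref{adm1} and \eqref{adm2} with strict inequalities. It satisfies \eqref{growth} for $1\leq r\leq m^3$, and the first half of \eqref{growth} for all $r\geq1$. Moreover $p_N<C\kappa^{-3/2}$ and
\begin{equation}\label{sizes}
c_j\leq\frac C{\sqrt{\log\xi_j}}\quad(j\geq0),\qquad
c_j\geq\frac{20}{\log p_j}\quad(j\geq1),\qquad
c_0\geq\frac1{C\sqrt{\log R}}.
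\end{equation}
\end{proposition}

The proof occupies the rest of the section.

\subsection{Elementary moves}
Put $\ell(y)=\log(2+y)$ and
$$W(y)=\sum_ic_i\big(k(y,p_i)-k(0,p_i)\big)-\kappa y.$$
Then $W(0)=0$, and $W(y)=w(y)-\kappa y$ if $y$ is not one of the $p_j$. For $j\geq1$, $W(p_j)$ is the limit of $W(y)-2c_j\log|y-p_j|$ as $y\to p_j$.

Transferring a mass $t$ from $a$ to $b$ changes $\E$ by
$$2t(W(b)-W(a))-t^2d(a,b)-\Lambda\,\Delta N,$$
where $d(a,b)=2k(a,b)-k(a,a)-k(b,b)$ and $\Delta N$ is the change in $N$. So for $b\in\{0\}\cup[1,\infty)$, and $t>0$ at most the mass at $a$,
\begin{equation}\label{transfer}
2t(W(b)-W(a))\leq t^2d(a,b)+\Lambda\,\Delta N+C_0.
\end{equation}
We have $d(0,b)=3\log b+\log2$, and for $a,b\geq1$,
$$d(a,b)=4\log|a-b|+\log\frac{4ab}{(a+b)^2}\leq4\log|a-b|.$$
We shall use that $k(y,p)$ decreases on $[0,p)$, increases on $(p,\infty)$, and is a concave function of $\log y$ on each of these intervals.

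\begin{lemma}
For $j\geq1$,
\begin{equation}\label{merge}
c_{j-1}c_j\log(p_j-p_{j-1})\geq20C_0.
\end{equation}
\end{lemma}
\begin{proof}
If $j\geq2$, merge the two masses at their barycenter in the variable $\log y$. By concavity, the confining term and the interaction with the other points do not decrease. The terms involving only these two points change by $-c_{j-1}c_jd(p_{j-1},p_j)$, and $N$ drops by one. Hence $\Lambda-4c_{j-1}c_j\log(p_j-p_{j-1})\leq C_0$.

If $j=1$, move $c_1$ to the origin. Monotonicity replaces concavity, and we get $\Lambda-2c_0c_1\log p_1\leq C_0$.
\end{proof}

\begin{lemma}\label{l-upper}
If $y>0$ is not one of the $p_j$, then $W(y)\leq C\sqrt{\ell(y)}$.
\end{lemma}
\begin{proof}
By monotonicity, $W(y)\leq c_0\log y$ for $0<y\leq p_1$. (Take $p_1=\infty$ if $N=0$.) So we may assume $y\geq1$. Let $t=\ell(y)^{-1/2}$.

If $c_0\geq t$, apply \eqref{transfer} with $a=0$ and $b=y$. If $c_0<t$ and $y<p_1$, we are done. If $c_0<t$ and $y>p_1$, then $W(p_1)\leq\sqrt{\ell(y)}$, and $c_1\geq t$ by \eqref{merge}. Then apply \eqref{transfer} with $a=p_1$ and $b=y$.
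\end{proof}

\subsection{Growth of the mass}
The exponent $1/3$ enters through the following identity.

\begin{lemma}
Let $I(r)=\int_0^\pi P(re^{i\theta})\sin(\theta/3)\,d\theta$. Then
\begin{equation}\label{identity}
I(r)=\frac14\int_0^\infty\min\Big(\frac yr,\frac ry\Big)^{1/3}w(y)\,\frac{dy}y,
\end{equation}
and for $r\geq1$,
\begin{equation}\label{cheb}
\frac32\int_1^rn(s)\frac{ds}s\leq I(r)\leq\frac32P(-r).
\end{equation}
\end{lemma}
\begin{proof}
The function $P$ is harmonic in the upper half-plane, and $\partial_\theta P=0$ at $\theta=\pi$. Two integrations by parts give, in the variable $t=\log r$ and in the sense of distributions,
$$I''-\tfrac19I=\tfrac13\big(\tfrac12P(-r)-P(r)\big)=-\tfrac16w(r).$$
The right side of \eqref{identity} solves the same equation. Both sides grow at most linearly in $|t|$, so they agree.

On $[0,\pi]$, both $P(re^{i\theta})$ and $\sin(\theta/3)$ are nondecreasing. The first has mean value $\int_1^rn(s)\,ds/s$, and the second has integral $3/2$. So \eqref{cheb} follows from Chebyshev's integral inequality.
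\end{proof}

Let $Y=m/\kappa=(m/\varepsilon)^3$. For $y\geq Y$ and $p\geq0$, $k(y,p)$ exceeds the mean of $k(\cdot,p)$ over $[Y/2,Y]$ by at most $C+2\log(y/Y)$. Together with lemma \ref{l-upper}, this gives for all $y>0$
$$w(y)\leq C\sqrt{\ell(y)}+Cm\log(1+y/Y).$$
Insert this in \eqref{identity}. Since $mY^{-1/3}=\varepsilon$,
\begin{equation}\label{Iupper}
I(r)\leq C\sqrt{\ell(r)}+C\varepsilon r^{1/3}.
\end{equation}

Let $L=\log(1/\varepsilon)$. Taking $r=\varepsilon^{-2}$ in \eqref{cheb} and \eqref{Iupper} gives $n(1/\varepsilon)\leq C/\sqrt L$. In particular $c_0\leq C/\sqrt L$, so $N\geq1$. If $p_1\leq1/\varepsilon$, then \eqref{merge} gives $\log p_1\geq L/C$. We may therefore fix $\gamma$ such that $p_1>R=\varepsilon^{-\gamma}$ in all cases.

For $r\geq R$ we have $n(r)\leq I(er)\leq r^{1/3}$ if $\varepsilon$ is small, and for $r<R$ we have $n(r)=c_0\leq1$. Thus $n(r)\leq r^{1/3}$ for all $r\geq1$. In particular $p_N\geq m^3$.

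\subsection{Size and separation of the necks}\label{s-sep}
Fix $j\geq1$, and put $x=p_j$ and $D=x^{3/5}$. Let $\mu$ be the probability measure on $[x/2,3x/2]$ with density proportional to $((y-x)^2+D^2)^{-1}$. For real $a$ we have
\begin{equation}\label{poisson}
\Big|\int\log|y-a|\,d\mu(y)-\log|x+iD-a|\Big|\leq C\,\frac{D\log x}{\max(x,|a|)}.
\end{equation}
If $|a-x|\geq x$, both terms equal $\log|x-a|+O(Dx/(x-a)^2)$, because $\mu$ is symmetric about $x$ with variance $O(Dx)$. If $|a-x|<x$, apply the Poisson formula to $\log(|y-a|/x)$. The range $|y-x|>x/2$ has harmonic measure $O(D/x)$ and contributes $O(D/x)$, which gives \eqref{poisson}.

We sum these estimates for $a=\pm p_i$ with weights $c_i$. As $n(r)\leq r^{1/3}$, the total error is $O(x^{-2/5+1/3}\log x)$, which is less than one. The term $\kappa y$ has mean $\kappa x$. We obtain
\begin{equation}\label{jensen}
\int\big(W(y)-2c_j\log|y-x|\big)\,d\mu\geq W(x)-1+2\sum_{l\neq j}c_l\log\frac{|x+iD-p_l|}{|x-p_l|}.
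\end{equation}
All terms of the last sum are nonnegative.

\emph{Sizes.} By \eqref{jensen}, by \eqref{poisson} with $a=x$, and by lemma \ref{l-upper},
$$W(x)+c_j\log x\leq C\sqrt{\log x}.$$
If $c_j\geq t=\ell(x)^{-1/2}$, then \eqref{transfer} with $a=x$ and $b=0$ gives $W(x)\geq-C\sqrt{\log x}$. So $c_j\leq C/\sqrt{\log x}$ in all cases. In particular all weights are less than one, and \eqref{merge} gives $c_j\geq20/\log p_j$. Hence $20j/\log p_j\leq n(p_j)\leq p_j^{1/3}$, so $p_j>j^{8/3}$.

\emph{Separation.} Move the whole mass $c_j$ to $y$. By \eqref{transfer} with $\Delta N=0$,
$$2c_j\big(W(y)-2c_j\log|y-x|-W(x)\big)\leq C_0.$$
Average over $\mu$, and keep only the term $l=j-1$ in \eqref{jensen}. With $\delta=p_j-p_{j-1}$ we get $c_{j-1}c_j\log(D/\delta)\leq C_0$. Comparison with \eqref{merge} gives $\log(D/\delta)\leq\frac1{20}\log\delta$, that is $\delta\geq p_j^{4/7}$. So \eqref{adm1} holds strictly.

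\subsection{The necks do not escape}
Moving all of $c_j$ to the origin in \eqref{transfer} gives $W(p_j)\geq-2\ell(p_j)$. By \eqref{far},
$$W(y)\geq-C\ell(y)+2\log|y-p_j|\qquad\text{for }0<|y-p_j|\leq1.$$
By concavity in $\log y$, we get $W\geq-C\ell$ on each $[p_j+1,p_{j+1}-1]$.

On $[0,p_1-1]$, the function $w(y)-c_0\log y$ is concave in $y$ and vanishes at $0$. So it is at least $-C\ell(p_1)y/p_1$, hence at least $-C\ell(y)$.

On $[p_N+1,\infty)$, $w$ increases, so $w(y)\geq\kappa p_N-C\ell(y)$. Directly from its definition, $w(y)\geq m$ for $y\geq10p_N$.

Inserting these bounds in \eqref{identity}, we find for $1\leq r\leq p_N$
\begin{equation}\label{Ilower}
I(r)\geq C^{-1}(r/p_N)^{1/3}(\kappa p_N+m)-C\ell(r)\geq C^{-1}\varepsilon r^{1/3}-C\ell(r),
\end{equation}
because $\kappa p_N+m\geq(\kappa p_N)^{1/3}m^{2/3}=\varepsilon p_N^{1/3}$. With \eqref{cheb}, this completes the proof of \eqref{growth}. Taking $r=1$ and using \eqref{Iupper} gives $p_N<C\kappa^{-3/2}$.

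Finally suppose $p_1\geq\varepsilon^{-6}$, and take $r=\varepsilon^{-4}$. Then
$$P(-r)\leq\log r+r\sum_{j\geq1}c_j/p_j\leq\log r+Crp_1^{-2/3}\leq CL.$$
This contradicts \eqref{Ilower} for small $\varepsilon$. So $p_1<\varepsilon^{-6}$, and \eqref{merge} gives $c_0\geq20/(c_1\log p_1)\geq1/(C\sqrt L)$. This proves \eqref{sizes}, which implies \eqref{adm2} strictly. \qed

\section{Proof of the main theorem}

In this section, $o(1)$ denotes a quantity which tends to zero as $R\to\infty$, uniformly over all $R$-admissible configurations. Neither $o(1)$ nor the constants $C$ depend on $N$ or $m$.

\subsection{Building blocks}
We use two blocks. The first is the catenoid $|z|=\cosh h$. The second is the Costa-Hoffman-Meeks surface of genus two \cite{HM}. It is embedded, has three horizontal ends, and has three vertical planes of symmetry, each orthogonal to a horizontal line in the surface. We place it so that it is $\Gamma$-invariant, and scale it so that its top end has logarithmic growth one.

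Each end of a block is a graph
$$h=a(\log|z|+\beta)+O(|z|^{-2}),\qquad a\in\{-1,0,1\},$$
with the corresponding estimates for derivatives. The constant $\beta$ depends on the block.

Let $\nu$ be the unit normal. The bounded Jacobi fields of the catenoid are spanned by $\nu_1,\nu_2,\nu_3$. Those of the second block form a space of dimension four \cite{N,Mo}, so they come from the translations and the rotation about the vertical axis. No nonzero combination of these Killing fields is $\Gamma$-invariant.

On the catenoid, fix a nonzero cut-off function $\zeta\geq0$ around the waist, invariant under all symmetries. Fix a large $T_0$. On each block, choose a smooth vector field $\mathbf n$, with the symmetries of $\nu$, such that $\mathbf n\cdot\nu>0$ and $\mathbf n=\pm e_3$ for $|z|\geq T_0/2$. On the catenoid we also ask that $\mathbf n=\nu$ on the support of $\zeta$.

\subsection{Surfaces with jumps}
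Consider an admissible configuration. For $q=\pm p_j$, let $B_q$ be the part $|z|\leq T_0$ of a block, scaled by $c_j$ and translated by $(q,0)$. We use the catenoid if $j\geq1$ and the other block if $j=0$. Let $B$ be the union of the $B_q$.

Let $Z_1=\{p_j\}_{j\geq0}$, $Z_2=Z$ and $Z_3=-Z_1$. The sheet $\Omega_k$ is $\C$ minus the disks $D(q,T_0c_j)$, $q\in Z_k$. We glue the boundary circles of $B_q$, from bottom to top, to the sheets which have a hole at $q$. This gives an oriented surface $\Sigma$, on which $\mathbf n$ extends as $\pm e_3$. For a gluing circle $e$, let $v_e$ be the function whose graph is the corresponding end of the scaled block, and let $a_e\in\{-c_j,0,c_j\}$ be its logarithmic growth.

A \emph{surface with jumps} is a $\Gamma$-equivariant immersion $X$ of the pieces $\Omega_k$ and $B_q$, such that along each circle $e$ the two sides fit together smoothly after a vertical translation. The jump $s_e$ is the height on the side of the sheet minus the height on the side of the block.

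Let $b=\sum_{j\geq1}c_j\log p_j$, and put $\hat u_1=u_1-b$, $\hat u_2=u_2$, $\hat u_3=u_3+b$. Then $\hat u_k-(k-2)m\log|z|$ tends to zero at infinity. Near $q\in Z_k$ we write
$$\hat u_k=a_e\log|z-q|+h_e(z)$$
with $h_e$ harmonic. The approximate solution $X^0$ is the inclusion on $B$, and the graph of a function $u_k^0$ on $\Omega_k$. This function equals $\hat u_k$ outside the disks $D(q,2r_j)$, and $v_e+s_e^0$ in $D(q,r_j)$, where
\begin{equation}\label{jump0}
s^0_e=h_e(q)+a_e(\log c_j-\beta).
\end{equation}
In between, we interpolate with a fixed radial cut-off function of $(z-q)/r_j$.

For surfaces with jumps having the same asymptotics as $X^0$, define
$$\J(X)=\lim_{r\to\infty}\Big(\Area(X\cap\{|z|\leq r\})-3\pi r^2-2\pi m^2\log r\Big)+2\pi\sum_ea_es_e.$$
If the vertical flux through $e$ is $2\pi a$, the first variation of area contains the term $-2\pi a\,\delta s_e$. So the critical points of $\J$ are the minimal surfaces with jumps which have vertical flux $2\pi a_e$ through each $e$.

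\subsection{Norms}
Choose a smooth function $\rho$ on $\Sigma$ which is $c_j$ times a fixed function on $B_q$, and is a regularized distance to $Z_k$ on $\Omega_k$. Divide the metric induced by $X^0$ by $\rho^2$. The new metric has uniformly bounded geometry. Sobolev norms and integrals over $\Sigma$ refer to it, and we recall that the $L^2$ norm of a 1-form is conformally invariant. We use the weight
$$\omega=(R^2+|z|^2)^{1/40}.$$
By \eqref{adm2}, $\omega\rho\geq1/C$.

We perturb $X^0$ to $X^\varphi=X^0+\varphi\mathbf n$. Here $\varphi$ is a function on the pieces which jumps by a constant across each circle, and $\varphi\mathbf n$ is $\Gamma$-equivariant. Thus $d\varphi$ is a 1-form on $\Sigma$. Put
$$\|\varphi\|_i=\|\omega\,d\varphi\|_{H^i(\Sigma)}+\|\omega\varphi\|_{L^2(B)}.$$
By the Sobolev inequality, the euclidean gradient of $\varphi$ is at most $C\|\varphi\|_2/(\omega\rho)$. So $\varphi$ has a limit at infinity on each sheet, and we require this limit to be zero. Integrate the gradient along the half-line from $z$ parallel to the imaginary axis, away from the real axis. The result is at most $C\|\varphi\|_2\,\omega^{-1}\log(R+|z|)$. Hence
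\begin{equation}\label{sup}
\sup_\Sigma|\varphi|\leq C\|\varphi\|_2,\qquad\|\varphi/c_j\|_{C^1(B_q)}\leq C\|\varphi\|_2,
\end{equation}
the second norm being taken on the unscaled block. We impose the side conditions
\begin{equation}\label{side}
\int_{B_q}\zeta\nu_1\varphi=\int_{B_q}\zeta\nu_3\varphi=0\qquad(q\neq0).
\end{equation}
A \emph{test function} is a function $\psi$ of the same kind, with compact support, which satisfies \eqref{side}. It is allowed to jump.

\begin{lemma}\label{l-approx}
There is a 1-form $\alpha^0$ with $\|\omega\alpha^0\|_{H^2}=o(1)$ such that $\delta\J(X^0)[\psi\mathbf n]=\int\langle\alpha^0,d\psi\rangle$. Moreover
$$\frac{\J(X^0)}{2\pi}=\sum_{i,j}c_ic_jk(p_i,p_j)+f_0(c_0)+\sum_{j\geq1}f(c_j)+o(1),$$
where $f_0$ and $f$ are fixed bounded functions on $[0,1]$.
\end{lemma}
\begin{proof}
By \eqref{far}, $|\nabla h_e|\leq\Theta_j:=C\xi_j^{-1/2}\log\xi_j$ on $D(q,2r_j)$. Since $\xi_j\geq\max(R,j^{8/3})$,
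\begin{equation}\label{sum}
\sum_j\xi_j^{1/10}\big(\Theta_j^2r_j^2+r_j^{-2}\big)\leq C\sum_j\xi_j^{-2/5}\log^2\xi_j=o(1).
\end{equation}
Let $\Omega'_k$ be $\C$ minus the disks $D(q,r_j)$, $q\in Z_k$, and let $g=\sum_{q\in Z_k}|z-q|^{-1}$. We claim that
\begin{equation}\label{g4}
\int_{\Omega_k'}\omega^2g^4\,dx\,dy=o(1).
\end{equation}
The largest term of $g$ is handled by \eqref{sum}. Where $s\leq R+|z|\leq2s$, the sum of the other terms is at most $Cs^{-1/2}\log s$. By Minkowski's inequality and \eqref{adm1}, the $L^2$ norm of $g$ on this part of $\Omega'_k$ is at most $Cs^{3/8}\sqrt{\log s}$. So this region contributes $O(s^{-3/20}\log^3s)$. Summing over dyadic $s\geq R$ proves \eqref{g4}.

On the annulus $r_j\leq|z-q|\leq2r_j$, the vector fields $\nabla v_e/\sqrt{1+|\nabla v_e|^2}$ and $\nabla\hat u_k$ are divergence free, have the same flux $2\pi a_e$, and differ by $O(\Theta_j+r_j^{-3})$. Cut off the stream function of their difference. This gives a divergence free field $V_k$ on $\Omega_k$, equal to the first field inside the annuli and to the second outside.

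Since $\int V_k\cdot\nabla\psi$ is a boundary term, the first variation formula gives the first statement. Here $\alpha^0$ vanishes on $B$, and on $\Omega_k$ it corresponds to
$$\pm\Big(\nabla u_k^0\big/\sqrt{1+|\nabla u_k^0|^2}-V_k\Big).$$
This field vanishes in $D(q,r_j)$, is $O(\Theta_j+r_j^{-3})$ in the annuli, and is $O(g^3)$ elsewhere. Each derivative costs a factor $C/\rho$. So $\|\omega\alpha^0\|_{H^2}=o(1)$ by \eqref{sum} and \eqref{g4}.

We now compute the area. Over $D(q,r_j)$, the scaled block has area
$$\sum_e\big(\pi r_j^2+\pi a_e^2\log(r_j/c_j)\big)+\beta'c_j^2+O(r_j^{-2}),$$
where the sum is over its ends and $\beta'$ depends only on the block. On $\Omega_k'$ we may replace the area element by $1+\frac12|\nabla u_k^0|^2$, by \eqref{g4}. We may then replace $u_k^0$ by $\hat u_k$, with an error $O(\Theta_j^2r_j^2+r_j^{-2})$ for each annulus. Indeed, the cross term is an integral over $|z-q|=r_j$, where $u_k^0-\hat u_k$ has mean $O(r_j^{-2})$. By Green's formula, $\frac12\int_{\Omega'_k}|\nabla\hat u_k|^2$ is, apart from its logarithmic divergence,
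$$-\pi\sum_e\big(a_e^2\log r_j+a_eh_e(q)+O(\Theta_j^2r_j^2)\big).$$
Adding everything and using \eqref{jump0}, we get
$$\J(X^0)=\pi\sum_e\big(a_eh_e(q)+a_e^2(\log c_j-2\beta)\big)+\sum_q\beta'c_j^2+o(1).$$
From the definition of $\hat u_k$, $\sum_ea_eh_e(q)=2\sum_{i,j}c_ic_jk(p_i,p_j)$. The remaining terms are multiples of $c_j^2\log c_j$ and $c_j^2$.
\end{proof}

\subsection{The minimal surface equation}
Let $Q(\varphi,\psi)$ be the second derivative of $\varphi\mapsto\Area(X^\varphi)$ at $0$. Let $B'\subset B$ correspond to the parts $|z|\leq T_0/2$ of the blocks.

\begin{lemma}\label{l-linear}
Let $R$ be large. Let $\alpha$ be a 1-form and $F$ a function supported in $B'$, both with the symmetries of $\varphi$, such that $\|\omega\alpha\|_{H^2}+\|\omega F\|_{H^1}<\infty$. There is a unique $\varphi$ of finite norm which satisfies \eqref{side} and
\begin{equation}\label{lin}
Q(\varphi,\psi)=\int\langle\alpha,d\psi\rangle+\int F\psi
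\end{equation}
for all test functions $\psi$. Moreover $\|\varphi\|_2\leq C(\|\omega\alpha\|_{H^2}+\|\omega F\|_{H^1})$.
\end{lemma}

We postpone the proof to appendix \ref{app}.

\begin{proposition}\label{p-solve}
Let $R$ be large. For every admissible configuration there is $\varphi$, satisfying \eqref{side} and $\|\varphi\|_2=o(1)$, such that $X=X^\varphi$ has $\delta\J(X)[\psi\mathbf n]=0$ for all test functions. The surface $X$ depends in a $C^1$ way on the $p_j$ and $c_j$, and $\J(X)=\J(X^0)+o(1)$.
\end{proposition}
\begin{proof}
The jump term of $\J$ is affine in $\varphi$, so
$$\delta\J(X^\varphi)[\psi\mathbf n]=Q(\varphi,\psi)+\int\langle\alpha^0+\alpha(\varphi),d\psi\rangle+\int F(\varphi)\psi.$$
Here $\alpha(\varphi)/\rho$ and $F(\varphi)/\rho$ are smooth functions of $(\varphi/\rho,d\varphi/\rho)$, with uniformly bounded derivatives, which vanish to second order at $0$. Outside $B'$ the field $\mathbf n$ is constant, so there $F$ vanishes and $\alpha$ depends only on $d\varphi$.

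Since $H^2$ is an algebra and $\omega\rho\geq1/C$, the map $\varphi\mapsto(\alpha(\varphi),F(\varphi))$ has Lipschitz constant $O(\delta)$ on the ball $\|\varphi\|_2\leq\delta$, for the norms of lemma \ref{l-linear}. The contraction principle gives a unique solution in a fixed small ball, and $\|\varphi\|_2\leq C\|\omega\alpha^0\|_{H^2}=o(1)$. Integrating the displayed formula along $t\varphi$, $0\leq t\leq1$, gives $\J(X)-\J(X^0)=o(1)$.

To compare nearby configurations, identify the surfaces $\Sigma$ by a smooth equivariant family of diffeomorphisms. We take them to be the identity of the unscaled block on a neighborhood of each $B_q$, and the identity in $z$ near infinity. Then $X^0$ depends smoothly on the parameters, while $\mathbf n$ and \eqref{side} are fixed. The implicit function theorem gives the $C^1$ dependence.
\end{proof}

By the Lagrange multiplier rule, $X$ has the prescribed fluxes and is minimal outside the supports of $\zeta$. More precisely, there are numbers $\lambda_j,\lambda_j'$ such that for every equivariant variation $V$ through surfaces with jumps, vanishing at infinity,
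\begin{equation}\label{mult}
\delta\J(X)[V]=\sum_{j\geq1}\int_{B_{p_j}}\zeta\,(\lambda_j\nu_1+\lambda_j'\nu_3)\,\frac{V\cdot\nu^X}{\mathbf n\cdot\nu^X}.
\end{equation}
Here $\nu^X$ is the normal of $X$, and $\nu^X=\nu+o(1)$ on $B$ by \eqref{sup}.

\subsection{Balancing and the period problem}
It remains to get rid of the multipliers and the jumps. Extend $f_0$ and $f$ by constants to $[1,\infty)$, and let
$$\E^*=\E+f_0(c_0)+\sum_{j\geq1}f(c_j),\qquad C_0=1+6\max(\sup|f_0|,\sup|f|).$$
With this $C_0$, take $\Lambda$, $\varepsilon$, $R$, $m$ and $\kappa$ as in section \ref{s-conf}.

The function $\E^*$ is bounded from above on the set of all configurations of mass $m$. Indeed $k(x,y)\leq\ell(x)+\ell(y)$, the confining term is linear, and $f\leq\Lambda$. Any configuration with $\E^*\geq\sup\E^*-1$ is almost maximal.

Let $\mathcal A$ be the set of admissible configurations of mass $m$ with $p_N\leq C\kappa^{-3/2}$, where $C$ is given by proposition \ref{p-conf}. It is a finite union of compact sets, one for each $N$. Choose a configuration in $\mathcal A$ which maximizes
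$$\mathcal G=\frac{\J(X)}{2\pi}-2\kappa\sum_jc_jp_j-\Lambda N.$$
By lemma \ref{l-approx} and proposition \ref{p-solve}, $|\mathcal G-\E^*|\leq1/4$ on $\mathcal A$ if $\varepsilon$ is small. By proposition \ref{p-conf}, $\mathcal A$ contains a configuration with $\E^*\geq\sup\E^*-1/2$. So our maximizer has $\E^*\geq\sup\E^*-1$, and proposition \ref{p-conf} applies to it as well. It satisfies all the inequalities defining $\mathcal A$ strictly. Hence it is a critical point of $\mathcal G$ under the single constraint $\sum c_j=m$.

For $j\geq1$, let $\sigma_j$ be the upper jump of $B_{p_j}$ minus its lower jump. Let $\sigma_0$ be the top jump of $B_0$. By symmetry, the bottom jump of $B_0$ is $-\sigma_0$, its middle jump is zero, and $\sum_ea_es_e=2\sum_{j\geq0}c_j\sigma_j$.

\begin{lemma}\label{l-period}
At the maximizer, $|\lambda_j|+|\lambda_j'|\leq C\kappa$ and $|\sigma_j-\sigma_0|\leq C\kappa p_j$ for all $j\geq1$.
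\end{lemma}
\begin{proof}
We apply \eqref{mult} to three variations. First translate $B_{p_j}$ vertically and $B_{-p_j}$ symmetrically, leaving the other pieces fixed. This does not change $\J$. Since $\int\zeta\nu_1\nu_3=0$, we get $\lambda_j'=o(1)(|\lambda_j|+|\lambda_j'|)$.

Next take $V=\partial X/\partial p_j$. Write $\dot\varphi$ for the derivative of $\varphi$. Then $V=e_1+\dot\varphi\mathbf n$ on $B_{p_j}$, and $V=\dot\varphi\mathbf n$ on the other $B_{p_i}$. As $\dot\varphi$ satisfies \eqref{side}, it does not contribute to \eqref{mult}. Criticality gives
$$4\pi\kappa c_j=\lambda_j\int\zeta\nu_1^2+o(1)(|\lambda_j|+|\lambda_j'|).$$
This proves the first estimate.

Finally increase $c_j$ and decrease $c_0$ at unit rate. For the same reason, \eqref{mult} is $O(|\lambda_j|+|\lambda'_j|)$. The explicit dependence of $\J$ on the $a_e$ contributes $4\pi(\sigma_j-\sigma_0)$. By criticality, the sum of these two terms is $4\pi\kappa p_j$.
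\end{proof}

Raise the first sheet by $\sigma_0$ and lower the third by $\sigma_0$. This removes the jumps of $B_0$. Then translate each $B_{\pm p_j}$ vertically to fit the second sheet. The remaining jumps are $\pm(\sigma_j-\sigma_0)$. Call $U_k$ the functions whose graphs are the new sheets.

Let $w_j$ be the limit of $w(z)-2c_j\log|z-p_j|$ as $z\to p_j$. By \eqref{sizes}, all $c_j$ are $o(1)$. So \eqref{jump0} and \eqref{sup} give $\sigma_0=b+o(1)$ and $\sigma_j=b+w_j+o(1)$. Therefore
\begin{equation}\label{close}
U_k=u_k+o(1)\ \text{ on }\Omega'_k,\qquad w_j=\sigma_j-\sigma_0+o(1).
\end{equation}

\subsection{Passing to the limit}
Fix $\varepsilon$ and let $m\to\infty$, so that $\kappa\to0$. Along a subsequence, each $p_j$ converges in $[R,\infty]$, and each $c_j$ converges. Since $n(r)\leq r^{1/3}$, the terms of $P$ with $p_j\geq S$ contribute $O(|z|S^{-2/3})$ when $|z|\leq S/2$. So $P$ converges to the function associated with the points which remain finite, and \eqref{growth} holds for this limit. As $P(-r)$ grows faster than $\log r$, infinitely many points remain finite, hence all of them. The limit sequence is admissible and satisfies \eqref{sizes}, so $c_j\to0$.

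The functions $\varphi$ are bounded in $H^3_{\rm loc}$, so the surfaces subconverge in $C^1_{\rm loc}$. By lemma \ref{l-period}, each multiplier and each jump tends to zero. The limit is therefore a weakly minimal immersion of class $C^{1,1/2}$ without jumps. It is smooth by elliptic regularity. Call it $M$. Its projection to $\C$ is proper. The estimates on $\varphi$ and \eqref{close} persist, and now $w_j=o(1)$ for all $j\geq1$.

As in the proof of \eqref{g4}, $\int|\nabla U_k|^2=O(r^{3/4}\log^2r)$ over $\Omega'_k\cap D(0,r)$. The pieces over those disks $D(\pm p_j,r_j)$ which meet $D(0,r)$ have total area $O(r^{7/8})$. This proves point (3) of theorem \ref{th2}.

\subsection{Embeddedness}
We first show that $w\geq1$ outside the disks $D(p_j,r_j)$, $j\geq0$. On $\partial D(p_j,r_j)$ with $j\geq1$, we have by \eqref{sizes}
$$w=2c_j\log r_j+w_j+o(1)\geq10-o(1).$$
On $\partial D(0,r_0)$, $w=c_0\log r_0+o(1)$, which is large by \eqref{sizes}. On $(p_j,p_{j+1})$, $w$ is a concave function of $\log y$. So $w\geq1$ on the positive real axis outside the disks.

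Let $G$ be the complement of this half-axis and of the closed disks. In $G$ the function $w$ is superharmonic, and $n(r)\leq r^{1/3}$ gives $w\geq-C(1+|z|)^{1/3}\ell(|z|)$. The function $\operatorname{Re}(-z)^{2/5}$ is harmonic in $G$ and at least $|z|^{2/5}/C$. Apply the minimum principle to $w+\delta\operatorname{Re}(-z)^{2/5}$ and let $\delta\to0$. This gives $w\geq1$ in $G$.

By \eqref{close} and symmetry, $U_1<U_2<U_3$ outside all the disks $D(\pm p_j,r_j)$, and on their boundaries.

Now consider one disk $D(q,r_j)$. By \eqref{sup}, the image of $B_q$ is $C^1$-close to the scaled block. Since $\mathbf n$ is vertical near $\partial B_q$, this image is embedded and lies over $\overline{D(q,T_0c_j)}$. Over the remaining annulus it continues as two or three minimal graphs. They are ordered in the same way on both boundary circles, so they are disjoint by the maximum principle.

If $q=p_j$ with $j\geq1$, there is also the third sheet. It is a minimal graph over the whole disk, and it lies above both boundary curves of the neck. By the maximum principle it lies above the neck. The case $q=-p_j$ is symmetric. So $M$ is embedded, and theorem \ref{th2} is proved. \qed

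\appendix
\section{Proof of lemma \ref{l-linear}}\label{app}

For $T_0\leq T\leq r_j$, let $B_q(T)$ be $B_q$ together with the adjacent annuli $|z-q|\leq Tc_j$. We view $\varphi$ as a function on $B_q(T)$ by removing the jumps. There $X^0$ is an exact scaled block. For $\psi$ compactly supported in $B_q(T)$,
$$Q(\varphi,\psi)=\int\nabla(\eta\varphi)\cdot\nabla(\eta\psi)-|\nabla\nu|^2\eta^2\varphi\psi,\qquad\eta=\mathbf n\cdot\nu.$$
This expression is invariant under scaling.

\medskip

\emph{Inner estimate.} Given $T_1\geq T_0$ and $\delta>0$, we claim that there are $T$ and $C'$ such that, for $R$ large, every solution of \eqref{side} and \eqref{lin} satisfies
\begin{equation}\label{inner}
\|\varphi\|_{H^1(B_q(2T_1))}\leq\delta\|d\varphi\|_{L^2(B_q(T))}+C'\|(\alpha,F)\|_{L^2(B_q(T))}.
\end{equation}
Otherwise we find, on one of the two unscaled blocks, a sequence with $T\to\infty$, left side equal to one, $\|d\varphi\|_{L^2}\leq1/\delta$, and data tending to zero. By Rellich's theorem and the Caccioppoli inequality, a subsequence converges in $H^1_{\rm loc}$. The limit $\varphi$ is nonzero, has finite Dirichlet integral, and solves the homogeneous problem.

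On an end, $\operatorname{div}(\eta^2\nabla\varphi)=0$. In a conformal coordinate, $\eta=|\nu_3|$ is smooth and positive at the puncture. As the Dirichlet integral is finite, the singularity is removable. So $\eta\varphi$ is smooth on the compactified block.

On the Costa-Hoffman-Meeks surface, $\eta\varphi$ is then a bounded equivariant Jacobi field, hence zero. On the catenoid, the Jacobi operator maps $\eta\varphi$ to a combination of $\zeta\nu_1$ and $\zeta\nu_3$. Integrating against $\nu_1$ and $\nu_3$ shows that this combination vanishes. So $\eta\varphi$ is a bounded Jacobi field, even under $z\mapsto\bar z$, and it is zero by \eqref{side}. This contradiction proves \eqref{inner}.

\medskip

\emph{Outer estimate.} Let $\omega_\tau=\min(\omega,\tau)$ for $\tau\geq1$. The weights $\omega_\tau^2$ satisfy the Muckenhoupt condition $A_2$ on $\C$, uniformly in $R$ and $\tau$. By the weighted Calder\'on-Zygmund theorem \cite[chapter V]{St}, if $\nabla v,H\in L^2(\C)$ and $\Delta v=\operatorname{div}H$, then
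\begin{equation}\label{cz}
\|\omega_\tau\nabla v\|_{L^2}\leq C_1\|\omega_\tau H\|_{L^2},
\end{equation}
with $C_1$ an absolute constant.

On a sheet, $Q(\varphi,\psi)=\int A\nabla\varphi\cdot\nabla\psi\,dx\,dy$ for a matrix field $A=\mathrm{Id}+O(|\nabla u_k^0|^2)$. By \eqref{far}, we can fix $T_1$ so that, for $R$ large, $|A-\mathrm{Id}|\leq1/(2C_1)$ outside the disks $D(q,T_1c_j)$. Let $S_e$ be the annulus $T_1c_j\leq|z-q|\leq2T_1c_j$ next to the circle $e$.

Let $\varphi$ solve \eqref{side} and \eqref{lin}, with $d\varphi\in L^2$. Extend $\varphi$ from the part of $\Omega_k$ outside the disks $D(q,T_1c_j)$ to a function $v$ on $\C$. We can do so with the $L^2$ norm of $\nabla v$ in each disk bounded by $C\|d\varphi\|_{L^2(S_e)}$.

Given $\psi\in C^\infty_c(\C)$, let $\psi_e$ be its mean on $S_e$. Use a cut-off function in $S_e$ to interpolate between $\psi$ outside and the constant $\psi_e$ inside. Extend the result by zero on $B$ and on the other sheets. This function is allowed in \eqref{lin}, because test functions may jump, and because we can average over $\Gamma$.

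By the Poincar\'e inequality on $S_e$, the resulting equation has the form $\Delta v=\operatorname{div}H$. Outside the disks $D(q,2T_1c_j)$ we have $|H|\leq|\nabla v|/(2C_1)+C|\alpha|$. In each of these disks, the $L^2$ norm of $H$ is at most $C\|(d\varphi,\alpha)\|_{L^2(S_e)}$. Applying \eqref{cz} on the three sheets gives
$$\|\omega_\tau d\varphi\|_{L^2}^2+\|\omega_\tau\varphi\|_{L^2(B)}^2\leq C\|\omega_\tau\alpha\|_{L^2}^2+C\sum_q\omega_\tau(q)^2\|\varphi\|^2_{H^1(B_q(2T_1))}.$$

Now use \eqref{inner} with $\delta$ small. For $R$ large, the sets $B_q(T)$ are disjoint, and on each of them $\omega_\tau$ is constant up to a factor two. So the terms containing $\delta$ can be absorbed, and
\begin{equation}\label{apriori}
\|\omega_\tau d\varphi\|_{L^2}+\|\omega_\tau\varphi\|_{L^2(B)}\leq C\|\omega_\tau(\alpha,F)\|_{L^2}.
\end{equation}

\medskip

\emph{Conclusion.} Consider the Hilbert space of functions $\varphi$ satisfying \eqref{side}, with norm $\|d\varphi\|_{L^2}+\|\varphi\|_{L^2(B)}$, modulo constants on the sheets. On this space, $Q$ is the sum of a coercive form and a compact form, since $B$ is compact. By \eqref{apriori} with $\tau=1$ it has no kernel. So \eqref{lin} has a unique solution by the Fredholm alternative.

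Letting $\tau\to\infty$ in \eqref{apriori} bounds $\|\varphi\|_0$. On each catenoid, $\varphi$ solves an elliptic equation with two multipliers. Testing against $\zeta\nu_1$ and $\zeta\nu_3$ bounds them by the local norms of $\varphi$ and of the data. Interior elliptic estimates, summed over a uniformly locally finite cover of $\Sigma$ by balls of fixed radius, then give the bound on $\|\varphi\|_2$. Finally we choose the constants on the sheets so that $\varphi$ vanishes at infinity. \qed

\begin{thebibliography}{99}

\bibitem{Bi} Y. Bi, {\it Minimal surfaces with density two at infinity}, arXiv:2611.08212.

\bibitem{CS} A. C.-P. Chu, D. Stern, {\it Minimal surface doublings and electrostatics for Schr\"odinger operators}, arXiv:2509.18630.

\bibitem{CM} T. H. Colding, W. P. Minicozzi II, {\it Minimal submanifolds confined in space}, arXiv:2605.15031.

\bibitem{Co} P. Collin, {\it Topologie et courbure des surfaces minimales proprement plong\'ees de $\R^3$}, Ann. of Math. 145 (1997).

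\bibitem{CKMR} P. Collin, R. Kusner, W. Meeks III, H. Rosenberg, {\it The topology, geometry and conformal structure of properly embedded minimal surfaces}, J. Differential Geom. 67 (2004).

\bibitem{DHLS} C. De Lellis, J. Hirsch, Z. Lihn, L. Spolaor, {\it Stationary varifolds with singularities II}, arXiv:2609.20647.

\bibitem{HP} L. Hauswirth, F. Pacard, {\it Higher genus Riemann minimal surfaces}, Invent. Math. 169 (2007).

\bibitem{HM} D. Hoffman, W. Meeks III, {\it Embedded minimal surfaces of finite topology}, Ann. of Math. 131 (1990).

\bibitem{K} H. Karcher, {\it Embedded minimal surfaces derived from Scherk's examples}, Manuscripta Math. 62 (1988).

\bibitem{LNW} F.-H. Lin, W.-M. Ni, J. Wei, {\it On the number of interior peak solutions for a singularly perturbed Neumann problem}, Comm. Pure Appl. Math. 60 (2007).

\bibitem{MR} W. Meeks III, H. Rosenberg, {\it The uniqueness of the helicoid}, Ann. of Math. 161 (2005).

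\bibitem{MW} W. Meeks III, M. Wolf, {\it Minimal surfaces with the area growth of two planes: the case of infinite symmetry}, J. Amer. Math. Soc. 20 (2007).

\bibitem{Mo} F. Morabito, {\it Index and nullity of the Gauss map of the Costa-Hoffman-Meeks surfaces}, Indiana Univ. Math. J. 58 (2009).

\bibitem{MT} F. Morabito, M. Traizet, {\it Non-periodic Riemann examples with handles}, Adv. Math. 229 (2012).

\bibitem{N} S. Nayatani, {\it Morse index and Gauss maps of complete minimal surfaces in Euclidean 3-space}, Comment. Math. Helv. 68 (1993).

\bibitem{PS} M. Petrache, S. Serfaty, {\it Next order asymptotics and renormalized energy for Riesz interactions}, J. Inst. Math. Jussieu 16 (2017).

\bibitem{St} E. M. Stein, {\it Harmonic analysis}, Princeton University Press, 1993.

\bibitem{T1} M. Traizet, {\it An embedded minimal surface with no symmetries}, J. Differential Geom. 60 (2002).

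\bibitem{T2} M. Traizet, {\it A minimal surface with one limit end and unbounded curvature}, Math. Z. (2012).

\end{thebibliography}
\end{document}
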